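# Which simply connected five-manifolds are Sasaki–Einstein

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all closed simply connected 5-manifolds that admit a Sasaki–Einstein metric, and all spin ones that admit a positive Sasakian structure. This solves Problems (1) and (3) of Boyer and Nakamaye. The two lists differ by four infinite series.

## 1. Introduction

A *Smale manifold* is a closed simply connected spin 5-manifold. It is determined by $H_2$ [Sm]. Put $M_\infty=S^2\times S^3$, and let $M_m$ be the Smale manifold with $H_2=(\mathbb Z/m)^2$. Every closed simply connected Sasaki–Einstein 5-manifold is a Smale manifold, and its Sasakian structure is positive. Boyer and Nakamaye [BN] asked which Smale manifolds are positive Sasakian and which are Sasaki–Einstein.

**Previous results.**

- Kollár [Ko1] showed that a positive Sasakian Smale manifold has the form $kM_\infty\#gM_m$, where $g\le1$, or $m=2$, or $(g,m)\in\{(2,3),(3,3),(4,3),(2,4),(2,5)\}$. He proved that $k\le 8$ if $m\ge12$, that $k\ge1$ if $30\mid m$, and that $k=0$ for $(g,m)=(2,5)$. See [Ko3] for more on the extreme torsion groups.
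- Every $kM_\infty$ is Sasaki–Einstein, by work of Boyer, Galicki, Nakamaye and Kollár; see [Ko2].
- Many manifolds with $k>0$ and nonzero torsion are Sasaki–Einstein [BG, BN]. They include $M_\infty\#2M_3$, $M_\infty\#3M_3$ and $M_\infty\#2M_4$ [BN, Table 3].
- Park and Won [PW] completed the case $k=0$: every rational homology sphere allowed by Kollár's results is Sasaki–Einstein.
- It was conjectured that $kM_\infty\#nM_2$ is Sasaki–Einstein for $k\le8$ and all $n\ge2$. Jeong, Kim, Park and Won [JKPW] proved the case $k=2$; the cases $k\le1$ were known earlier.

**Main Theorem.** *A Smale manifold $kM_\infty\#T$, with $T$ a rational homology sphere, admits a Sasaki–Einstein metric, respectively a positive Sasakian structure, if and only if it appears in the corresponding column below.*

| $T$ | Sasaki–Einstein | positive Sasakian |
|---|---|---|
| $S^5$, or $nM_2$ with $n\ge1$ | all $k$ | all $k$ |
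| $M_3,\ M_4,\ M_5$ | $k\le 8$ | all $k$ |
| $M_m$, $m\ge6$ not divisible by 30 | $k\le8$ | $k\le8$ |
| $M_m$, $m$ divisible by 30 | $1\le k\le8$ | $1\le k\le 8$ |
| $2M_3$ | $k\le2$ | all $k$ |
| $3M_3,\ 2M_4$ | $k\le1$ | $k\le1$ |
| $4M_3,\ 2M_5$ | $k=0$ | $k=0$ |

*Moreover, each $kM_\infty\#nM_2$ with $n\ge1$ has infinitely many Sasaki–Seifert structures carrying Sasaki–Einstein metrics.*

Thus the conjecture above is true, even without the restriction $k\le8$. Also, manifolds such as $9M_\infty\#M_3$ and $3M_\infty\#2M_3$ are positive Sasakian but carry no Sasaki–Einstein metric. To my knowledge no such Smale manifold was known.

The new ingredients are the constructions in Propositions 3.1, 3.3 and 3.4, and the bounds in Propositions 5.1 and 6.1. I recall that Jeong, Park and Won have proposed a conjectural list for the positive Sasakian problem. I have not been able to compare it with the last column, and individual entries may appear in their work.

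## 2. Reduction to surfaces

### Seifert bundles

We use the following facts from [Ko1, BG]. A positive Sasakian structure can be perturbed to a positive quasi-regular one. On a simply connected 5-manifold $M$, the latter is a Seifert bundle over an orbifold
$$(S,\Delta),\qquad \Delta=\sum(1-1/m_i)D_i,\qquad H:=-(K_S+\Delta)\ \text{ ample}.$$
The surface $S$ is rational. Locally analytically the pair is toric, and two branches of $\Delta$ through a point have coprime multiplicities. At most one $D_i$ has positive genus, and
$$H_2(M,\mathbb Z)=\mathbb Z^{\rho(S)-1}\oplus\bigoplus_i(\mathbb Z/m_i)^{2g(D_i)}.$$
The base of a quasi-regular Sasaki–Einstein structure is Kähler–Einstein.

If $H_2(M)$ has torsion, every positive Sasakian structure on $M$ is quasi-regular. Otherwise the base of a nearby quasi-regular structure would have an effective $\mathbb C^*$-action. This action would fix the positive genus curve $D_i$ pointwise. Then $S$ would be birational to $D_i\times\mathbb P^1$, which is impossible.

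Call a Fano orbifold $(S,\Delta)$ *admissible* if $\pi_1^{orb}=1$ and all isotropy groups act faithfully on the canonical bundle. The canonical circle bundle is then a manifold, with finite fundamental group generated by the fibre. Its universal cover is a positive Sasakian Smale manifold with base $(S,\Delta)$. It is Sasaki–Einstein if the base is Kähler–Einstein.

We check admissibility in two steps.

**Isotropy.** At a toric point, let $w,w'$ be the primitive ray generators multiplied by the orbifold multiplicities. The isotropy group is the lattice modulo $\langle w,w'\rangle$. It acts on the canonical bundle through the linear form equal to $1$ at $w$ and $w'$. So the action is faithful exactly when $w-w'$ is primitive.

**Fundamental group.** Our orbifolds contain an open set $\{\varphi(t,z)\neq0\}\subset B\times\mathbb C$, where $B=\mathbb C$ or $\mathbb C^*$, and $\varphi=0$ is a smooth branched double cover of $B$. The fundamental group of a general fibre has normal image, with quotient $\pi_1(B)$. This image is generated by a single meridian $c$, because the two punctures collide at a branch point. In homology, the meridian of a divisor $v$ is $v(\varphi)c+v(t)c'$, where $c'=0$ if $B=\mathbb C$.

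### K-stability

For a prime divisor $v$ over $S$, let $A_\Delta(v)$ be its log discrepancy. Let $T_H(v)$ and $S_H(v)$ be its maximal and expected vanishing orders on $H$. We use three standard results.

- One has $T_H/3\le S_H<T_H$. Moreover, $S_H(v)$ is the limit, as $j\to\infty$, of the maximum of $v(D)$ over $j$-basis type divisors $D$ [BJ].
- A Kähler–Einstein Fano orbifold is K-semistable, that is, $A_\Delta\ge S_H$ [Be, Fu, Li].
- If $A_\Delta(v)>S_H(v)$ for all $v$, then $(S,\Delta)$ is K-stable and has an orbifold Kähler–Einstein metric [Fu, Li, LXZ]; see [JKPW, §2].

Inversion of adjunction and the classification of log canonical surface germs [KM] are used freely. On a Hirzebruch surface $\mathbb F_e$, we write $\sigma$ for the negative section and $F$ for the fibre class.

## 3. Constructions

**Proposition 3.1.** *For all $k\ge0$ and $n\ge1$, the manifold $kM_\infty\#nM_2$ has infinitely many Sasaki–Seifert structures with Sasaki–Einstein metrics.*

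*Proof.* Put $e=n+1$. Let $W=\mathbb F_e$ have rays
$$\sigma=(1,0),\quad F_1=(0,1),\quad \sigma_\infty=(-1,0),\quad F_2=(e,-1).$$
Take torus coordinates with $F_1=\{t=0\}$ and $\sigma_\infty=\{z=0\}$. Let $C\in|2\sigma+2eF|$ be defined by $\varphi=z(z-1)-tf(t)$, with $f$ general of degree $2e-1$. It is smooth of genus $n$ and disjoint from $\sigma$.

Take a large prime $\ell$, and an odd integer $q$ with $|q-\ell/2|\le3$ and $\ell\nmid eq+k^2+2$. Put $y=(\ell-q)/2+k$, and define
$$E=(-1,y),\quad P_0=2E,\quad P_{k+1}=(eq,-q),\quad P_i=P_{i+1}+(2i-1,2)\quad(1\le i\le k).$$
Then $P_1-P_0=(eq+k^2+2,-\ell)$, so every difference $P_{i+1}-P_i$ is primitive.

Let $S$ be the toric surface with rays $E,P_1,\dots,P_{k+1},\sigma_\infty$. Its Picard number is $k+1$. For $i\ge1$ write $P_i=m_iD_i$ with $D_i$ primitive, and set
$$\Delta=\tfrac12C+\sum_{i\ge1}(1-1/m_i)D_i .$$

*Ampleness.* The divisor of $\varphi/z^2$ gives $C\sim2\sigma_\infty+E$ on $S$. Hence $H\equiv\frac12E+\sum D_i/m_i$. The support function of this divisor equals $1$ at each $P_i$ and $0$ at $\sigma_\infty$. The polygon $\operatorname{conv}(P_0,\dots,P_{k+1})+\mathbb R_{\ge0}(-1,0)$ contains the origin in its interior and has a corner at every $P_i$. So $H$ is ample.

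*Isotropy.* At the fixed point of the cone $(E,P_1)$, the branch of $C$ through $(t,z)=(0,1)$ meets the end curve $F_1$ of the resolution chain transversally. So does $E$. Thus the germ $(S,C+D_1)$ is toric with the same lattice data as $(S,E+D_1)$, and its two vectors are $P_0$ and $P_1$.

At the fixed point of $(\sigma_\infty,E)$, use $\varphi$ in place of $z$ as a coordinate. The two vectors are then $(-2,0)$ and $(-1,y)$. The curve $C$ meets the open orbit of $F_2$ transversally, and the multiplicities $2$ and $q$ are coprime. Hence all isotropy groups act faithfully on the canonical bundle.

*Fundamental group.* The subgroup generated by $c$ is normal of order at most $2$, with cyclic quotient. So $\pi_1^{orb}$ is abelian. The curves $C,E,F_2$ give the relations $2c=0$, $c+yc'=0$ and $qc'=0$. If $k\ge1$, then $P_k$ also gives $(q-2)c'=0$. If $k=0$, then $\gcd(2y,q)=\gcd(\ell,q)=1$. In both cases $c'=c=0$.

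*Stability.* Let $\ell\to\infty$. Then $P_0/q\to(0,1)$, and $P_i/q\to(e,-1)$ for $i\ge1$. The log discrepancies of $F_1$ and $\sigma$ are given by the linear form equal to $1$ at $P_0$ and $P_1$. Therefore
$$qA_\Delta(F_1)\to1,\qquad qA_\Delta(F_2)=1,\qquad qA_\Delta(\sigma)\to2/e.$$
The moment polygon of $qH$ tends to the triangle with vertices $(0,-1)$, $(0,1)$, $(-2/e,-1)$. At these vertices the limiting vanishing orders are $0,2,0$ along $F_1$, and $2,0,0$ along $F_2$. So $qS_H(F_i)\to2/3$, and $A_\Delta(F_i)>S_H(F_i)$ for large $\ell$.

Put $h=A_\Delta(\sigma)$ and $u=A_\Delta(F_1)+A_\Delta(F_2)$. We may assume $h+u<1/2$. For an effective $D\equiv H$, the crepant transform of $\Delta+D$ on $W$ is
$$\tfrac12C+(1-h)\sigma+\sum_{i=1,2}(1-A_\Delta(F_i))F_i+D_W,\qquad 0\le D_W\equiv h\sigma+uF .$$
Its horizontal part restricts to $F_i$ with coefficient at most $1$ at $\sigma\cap F_i$, and at most $\frac12+h$ elsewhere. By inversion of adjunction, any $v$ centred in $F_i$ satisfies
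$$A_\Delta(v)-v(D)\ge v(F_i)\,\bigl(A_\Delta(F_i)-\operatorname{ord}_{F_i}D\bigr).$$
Apply this to basis type divisors maximizing $v(D)$ and pass to the limit. This gives $A_\Delta(v)>S_H(v)$.

Away from $F_1\cup F_2$ the pair on $W$ is log canonical. Along $\sigma$ this follows from inversion of adjunction on fibres. Elsewhere the multiplicity is at most $\frac12+h+u<1$. So all remaining $v$ satisfy $A_\Delta(v)\ge T_H(v)>S_H(v)$.

Thus $(S,\Delta)$ is admissible and Kähler–Einstein. The branch multiplicity $q$ is unbounded, so we obtain infinitely many structures. ∎

Most cases of the next statement are known [BG, BN]. We include a uniform proof.

**Proposition 3.2.** *For $1\le k\le8$ and $m\ge3$, the manifold $kM_\infty\#M_m$ is Sasaki–Einstein.*

*Proof.* Let $S$ be the blow-up of $\mathbb P^2$ at $k$ general points. Take a smooth $C\in|-K_S|$ and $\Delta=(1-1/m)C$. The fundamental group of the complement of a smooth plane cubic is generated by a meridian, which is killed by an exceptional curve. So $(S,\Delta)$ is admissible.

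Here $H\equiv C/m$. At a point $p\in C$, the Abban–Zhuang estimate [AZ] for the flag $p\in C$ bounds $A_\Delta/S_H$ below by the minimum of
$$\frac{A_\Delta(C)}{S_H(C)}=3\qquad\text{and}\qquad \Bigl(\frac1{H^2}\int_0^{1/m}\bigl((H-tC)\cdot C\bigr)^2dt\Bigr)^{-1}=\frac{3m}{9-k}>1 .$$
Away from $C$, the bound $\alpha(S)\ge1/3$ of [Ch] gives $A_\Delta\ge T_H>S_H$. ∎

**Proposition 3.3.** *The manifold $2M_\infty\#2M_3$ is Sasaki–Einstein.*

*Proof.* Take a smooth $C\in|2\sigma+6F|$ on $W=\mathbb F_3$ and a fibre $F_1$ transversal to it. Blow up the two points of $C\cap F_1$, with exceptional curves $E_1,E_2$, and contract $F_1$. This gives $S$ with $\rho=3$. Put $\Delta=\frac23C+\frac12\sigma$.

On the resolution, $H\equiv\frac16\sigma+\frac34F_1+\frac23(E_1+E_2)$. It has degree $\frac14$ on $\sigma$ and $\frac1{12}$ on each $E_i$, and the complement of its support is affine. So $H$ is ample on $S$. The vectors at the singular point are $(2,0)$ and $(-1,2)$. The curves $C$ and $E_1$ give $c^3=c^5=1$. Hence $(S,\Delta)$ is admissible.

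For an effective $D\equiv H$, the crepant transform of $\Delta+D$ on $W$ is
$$\tfrac23C+\tfrac12\sigma+\tfrac14F_1+D_W,\qquad 0\le D_W\equiv\tfrac16\sigma+\tfrac34F .$$
Every fibre has coefficient at most $1$. Inversion of adjunction on fibres shows that the pair is log canonical, except possibly where a fibre is tangent to $C$.

Let such a fibre have coefficient $s$. Let $D'$ be the horizontal part of $D_W$ with $\sigma$ removed, and put $h=D'\cdot F$. Then $h\le\frac16$ and $s+3h\le\frac34$. Take the $(2,1)$-weighted blow-up separating $C$ from the fibre. Its exceptional curve has coefficient at most $2s+h-\frac23<1$. The different on that curve has coefficients $\frac12,\frac23,s$ at three distinct points, plus an effective divisor of degree at most $h/2$. So the pair is log canonical there too, and $A_\Delta\ge T_H>S_H$. ∎

**Proposition 3.4.** *For $k\ge2$, the manifolds $kM_\infty\#M_m$ with $m=3,4,5$, and the manifold $kM_\infty\#2M_3$, are positive Sasakian.*

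*Proof.* Let $(b,m)$ be $(3,3)$, $(3,4)$, $(3,5)$ or $(5,3)$. On $\mathbb P(1,2,b)$ take $C=\{z^2=x^b+t^{2b}\}$, which has genus $(b-1)/2$, and $G=\{t=0\}$. They meet transversally at one smooth point.

Let $N$ be a large multiple of $2bm$, and put $y=N(m-1)/m+1$. Let $\pi:S\to\mathbb P(1,2,b)$ extract the divisor $E_0$ with weights $1$ on $C$ and $y$ on $G$, and blow up $k-1$ general points of $G$, giving $E_1,\dots,E_{k-1}$. With $\Delta=(1-\frac1m)C+(1-\frac1N)G$ we have
$$H\equiv\tau\,\pi^*G-\tfrac1N\sum E_i,\qquad \tau=2-b+\tfrac{2b}m+\tfrac1N>\tfrac15 .$$
This divisor is effective, and its support has affine complement. It is positive on each $E_i$, and $H\cdot G=\tau/(2b)-k/N>0$. So it is ample.

The successive differences of $(0,N),(1,y),(m,0)$ are primitive. At either singular point of $\mathbb P(1,2,b)$ the difference is $NG-\Gamma$, where $\Gamma$ is primitive and $\det(G,\Gamma)$ divides $N$. This vector is primitive too. Finally, $E_1$ and $E_0$ give $c^{2b}=c^{1-2by}=1$, so $c=1$. ∎

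## 4. Tools for the upper bounds

From now on $(S,\Delta)$ is the base of a positive Sasakian structure on $kM_\infty\#gM_m$, with $g\ge1$ and $m\ge3$. Let $C$ be the branch curve of genus $g$. Put $a=1-1/m$ and $\rho=\rho(S)=k+1$.

We will bound $\rho$ by viewing curves of $S$ as corners of convex lattice polygons.

### 4.1 Vertices

Let $Y\to S$ be the minimal resolution, and call its exceptional curves *contracted*. Write the pull-back of $K_S+\Delta$ as $K_Y+aC+B$, with $B\ge0$. Represent $H$ by a small multiple of a general very ample curve of large genus, and put $D=B+H$. Then $(Y,aC+D)$ is a klt pair with normal crossings, and $K_Y+aC+D\equiv0$.

Let $\alpha$ be the log discrepancy function of this pair. On any birational model, *the boundary* means the crepant transform of $aC+D$. A curve $\Gamma$ has coefficient $1-\alpha(\Gamma)$ in it.

A non-contracted curve $\Gamma\subset Y$, other than the support of $H$, has $\alpha(\Gamma)=1/n$, where $n\ge1$ is its orbifold multiplicity. We call the valuation $w=n\operatorname{ord}_\Gamma$ a **vertex**, and also say that $\Gamma$ is a vertex. Thus $\alpha(w)=1$, and $H$ meets $\Gamma$ in general points.

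We use two elementary facts.

**(V1)** If the boundary on a smooth model is effective and has multiplicity less than $1$ at a point, no curve of $Y$ is centred at that point.

**(V2)** A contracted curve meets $C$ at most once. If its coefficient is less than $1/3$, it is a $(-2)$-curve disjoint from $C$, and its coefficient is half the sum of those of its neighbours.

The first holds because such a pair is terminal. The second follows from the coprimality in §2 and adjunction.

### 4.2 Arms

Let $G$ be a curve on a model $Z$. Put $\varepsilon=\alpha(G)$ and $U=1/\varepsilon$. Suppose that $(Z,G+\Gamma)$ is analytically toric at $q\in G$, and that the boundary there is
$$(1-\varepsilon)G+(1-1/n)\Gamma+R,$$
where $R\ge0$ contains neither axis. If $\Gamma$ is not specified, it is general and $n=1$.

Define the *width* $r$ as $n$ times the order of the quotient singularity $q\in Z$. Put $\mu=(R\cdot G)_q$, and define the *cost* as $\kappa=\mu U$.

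For a valuation $w$ centred at $q$, let $y=w(G)$. Let $x$ be $r$ times its log discrepancy for $G+(1-1/n)\Gamma$; this is a positive integer. Inversion of adjunction gives
$$\alpha(w)=x/r+\varepsilon y-w(R),\qquad w(R)\le\mu x. \tag{1}$$
A vertex has $w(R)>0$, so it satisfies
$$\kappa\ \ge\ \frac{y-U(1-x/r)}{x}\ >0. \tag{2}$$

The monomial valuations at $q$ form a cone, which we call an *arm*. On it $\alpha$ is convex and piecewise linear, and $w(R)=\mu x$ near $G$. The bend of $\alpha$ along a monomial divisor is the intersection number of $R$ with the open orbit of that divisor. Hence the vertices inside the arm are corners of the convex polygon $\alpha=1$. This polygon runs from $U\cdot G$ to $n\Gamma$.

**Lemma 4.1.** *Let $\phi$ be a positive, homogeneous, convex, piecewise linear function on the cone spanned by $(0,1)$ and $w_\infty=(r,z_\infty)\in\mathbb Z^2$, where $r\ge2$. Suppose that $\phi(w_\infty)=1$, that $\phi$ is linear where $z\le0$, and that $\phi=(z+sx)/U$ near $(0,1)$ with $s\ge0$. Put $d=U-z-sx$. Then the number $j$ of lattice corners of $\phi=1$ in the open cone satisfies*
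$$j<\max(1,r-2)+d(w_\infty).$$

For an arm, $d(w_\infty)=r\kappa$.

*Proof.* Follow the polygon from $(0,U)$, where $d=0$. After the first corner, $d$ strictly increases and $z$ strictly decreases. The lattice corners with $x<r$ come first and have distinct values of $x$. Let $j_1\le r-1$ be their number.

Let $w$ be the first lattice corner with $x\ge r$, or $w_\infty$ if there is none. Then
$$j-j_1\le z(w)-z_\infty\le d(w_\infty)-d(w).$$
If $j_1\ge1$, then $d(w)>0$. This proves the claim unless $j_1=r-1\ge2$. In that case the last two of the $j_1$ corners lie in adjacent columns. The line through them has integer slope less than $-s$, and $w$ lies at least $1$ below it. So $d(w)>1$. ∎

Consider a valuation centred at a point of $G$ and lying in none of the chosen arms. After toric blow-ups, its centre is a point that is not torus-fixed, on a curve $\Gamma'$ which is $G$ or a monomial divisor. We say that it is *attached to* $\Gamma'$. Vertices of this kind are *side vertices*.

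**Lemma 4.2.** *Suppose that $\mu'=(R\cdot\Gamma')_{q'}\le\frac12$ at such a point $q'$. Then at most one vertex is centred at $q'$. It is obtained by $j\ge1$ successive blow-ups along $\Gamma'$, and $j\alpha(\Gamma')\le\mu'$.*

*Proof.* Apply (1) to $\Gamma'$, with $r=1$. A vertex must have $x=1$, so it is the $j$-th blow-up $E_j$ along $\Gamma'$. Then $\alpha(E_j)=1$ gives $j\alpha(\Gamma')\le\mu'$. The function $j\mapsto\alpha(E_j)$ is convex, has value $1$ at $j=0$, and bends at a vertex. This gives uniqueness. ∎

**Lemma 4.3.** *Let $Z$ have Picard number one and boundary $aC+(1-\varepsilon)G+R$, with $R\equiv\tau G$. Call a vertex* bad *if $w(R)>\tau w(G)$. If $(S,\Delta)$ is K-semistable and no vertex is bad, then $\tau\le3\varepsilon$. A vertex centred at a point of $G$ with $xG^2\le y$ is not bad.*

*Proof.* On a common resolution, add $H$ to the pull-back of $\tau G-R$. The result is numerically equivalent to $H$, so it is the pull-back of its image on $S$. That image is effective if no vertex is bad. Its order along $G$ is $\tau$, so $\tau\le T_H(G)\le3\varepsilon$. The last claim follows from (1) and $\mu\le\tau G^2$. ∎

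### 4.3 A ruling

As in [Ko1], we simplify the pair $(Y,C)$ by contractions. Successively contract $(-1)$-curves disjoint from $C$, obtaining $X$. The divisor $L=K_X+C$ is effective because $g\ge1$. It is nef, since a curve of negative $L$-degree would be a $(-1)$-curve disjoint from $C$.

The divisor $-(K_X+2L)\equiv mD+(m-3)L$ is big. The minimal model program for $K_X+2L$ contracts only $(-1)$-curves meeting $C$ once. It ends at a surface $W$ on which $C$ is smooth, and one of the following holds:

- $W=\mathbb P^2$, and $C$ is a cubic or a quartic;
- $W=\mathbb F_e$, with $C\cdot F=2$ and $K_W+C\equiv(g-1)F$.

In the second case $D\cdot F=2/m\le2/3$. Let $A$ be the log discrepancy function of $(W,C)$; it takes integer values. The *height* of a valuation in a fibre is its order on that fibre. Write $N$ for the number of vertices in a fibre. Then
$$\rho=2+\sum_{\text{fibres}}(N-1)-\#\{\text{horizontal contracted curves}\}. \tag{3}$$
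A fibre $F_0$ of $W$ is of one of two types.

**Type A: $F_0$ is transversal to $C$.** There are two arms from $F_0$ towards $C$, each of width $m$.

**Type D: $F_0$ is tangent to $C$.** Blow up the point of tangency twice along $C$, producing curves $E$ and then $G$. The fibre becomes $F_0+E+2G$. Contract the $(-2)$-curves $E$ and $F_0$. Then $G$ has a $C$-arm of width $m$ and two $A_1$-points.

In type D put $\varepsilon=\alpha(G)$. The horizontal part of $D$ has degree $1/m$ on $G$. So (1) gives $\alpha\ge\varepsilon y$ on the $C$-arm, where $A=y$. Moreover, vertices on this arm, including $G$, have distinct values of $y$. Applying (1) also at the $A_1$-points and at attaching points, we obtain throughout the fibre
$$\alpha\ge\varepsilon y+\tfrac13(A-y),\qquad \tfrac12\le y\le A. \tag{4}$$
By (4) and (2) respectively, we have:

**(D)** If $\varepsilon>1$, the only possible vertices are $\operatorname{ord}_E$ and $\operatorname{ord}_{F_0}$. If $\varepsilon\le1$, neither of these two valuations is a vertex.

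## 5. Genus at least two

**Proposition 5.1.** *If $(g,m)=(4,3)$ or $(2,5)$, then $\rho=1$. If $(g,m)=(3,3)$ or $(2,4)$, then $\rho\le2$. If $(g,m)=(2,3)$ and $(S,\Delta)$ is K-semistable, then $\rho\le3$.*

If $C$ is a plane quartic, then $m=3$ and $\deg D=1/3$. The boundary has multiplicity less than $1$ everywhere, so $\rho=1$ by (V1).

Now let $W=\mathbb F_e$. We have $e\le g+1$ and
$$D\equiv\tfrac2m\sigma+\Bigl(\tfrac{g+1+e}m-g+1\Bigr)F.$$
Bigness gives $e\ge1$. Let $b$ be the coefficient of $\sigma$. From $(D-b\sigma)\cdot\sigma\ge0$ we get $b\ge\frac{g-1}{g+1}\ge\frac13$.

Any other horizontal component of $B$, or any other horizontal contracted curve, has coefficient less than $1/3$. By (V2) it has degree $0$ against $K_Y+C$. This is impossible, because $K_Y+C$ is $(g-1)F$ plus an effective vertical divisor. So the horizontal part of $D$ is $b\sigma+H$, and
$$0<h:=H\cdot F=2/m-b\le1/m .$$

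Elementary transformations at the points of $C\cap\sigma$ let us assume that $W=\mathbb F_{g+1}$ and $C\cap\sigma=\emptyset$. The boundary stays effective because $a+b\ge1$. We no longer require $Y$ to dominate $W$.

For a fibre $F_0$ with coefficient $\beta$, put $\theta=\beta+(H\cdot\sigma)_{\sigma\cap F_0}$. Intersecting $D-b\sigma$ with $\sigma$ gives
$$\sum_{N\ge2}\theta\le(g+1)b-(g-1)\le1-3h. \tag{5}$$
The first inequality is strict if $\sigma$ is a vertex. The same upper bound holds for each individual $\theta$.

**Lemma 5.2.**

1. *If $\theta<b/2$, then $N=1$.*
2. *If $\theta<b$, then $N\le2$.*
3. *If $(g,m)=(2,3)$, $\sigma$ is contracted and $(S,\Delta)$ is K-semistable, then $N\le3$.*

*The lemma implies Proposition 5.1.* If $\sigma$ is a vertex, then $b=\frac12$ and $(g,m)=(2,3)$, and (5) gives $\sum\theta<b$. So $\rho\le3$ by (3).

Otherwise $\rho=1+\sum(N-1)$. Since $b<2/m$, the bound in (5) is less than $b/2$ for $(4,3)$ and $(2,5)$, less than $b$ for $(3,3)$ and $(2,4)$, and less than $3b/2$ for $(2,3)$. The stated bounds follow. ∎

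*Proof of Lemma 5.2.* At $\sigma\cap F_0$, convexity gives $\alpha(i\sigma+jF_0)\ge(1-b)i+(1-\theta)j$. So if $\theta<b$, the only possible monomial vertex at this point is $\sigma+F_0$. Its presence requires
$$0<\operatorname{mult}_{\sigma\cap F_0}H=1-b-\beta\le h,\qquad\text{hence}\qquad\beta\ge1-2/m. \tag{6}$$
In particular it is absent if $\theta<b/2$.

**Type A.** Take $G=F_0$, so $\varepsilon=1-\beta\ge3h$. By inversion of adjunction, $\alpha$ is at least $\varepsilon$ times the height. Lemma 4.2 then shows that every vertex other than $F_0$ is monomial at one of the three points of $F_0\cap(C\cup\sigma)$.

Suppose first that $\beta<\frac12$. All vertices have height $1$, and each of the three points carries at most one. A vertex $(x,1)$ on a $C$-arm has $\mu\ge\frac1m-\frac\beta x>0$. We distinguish three possibilities.

- If $F_0$ is a vertex, then $\beta=0$ and $\mu<h\le 1/m$. So the $C$-arms are empty, and (V1) gives $N=1$.
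- If both $C$-arms carry vertices, then $h\ge\frac2m-2\beta$, that is, $\beta\ge b/2$. Together with the preceding remarks, this proves part 1.
- If $\theta<b$ and $N=3$, then (6) gives $m=3$ and $\beta\ge\frac13$. Hence $x\ge2$ on both $C$-arms. Adding the three local intersections of $H$ with $F_0$ gives $h\ge(1-b-\beta)+(\frac23-\beta)=h+1-2\beta$, a contradiction.

Suppose next that $\beta\ge\frac12$. Then $m=3$ by (5). The two $C$-arms have total cost at most $hU\le\frac13$, so each has at most one vertex by Lemma 4.1. If $F_0$ is a vertex, the total is less than $\frac13$ and $U$ is an integer. By (2), an occupied arm then costs at least $\frac16$. So $F_0$ and the $C$-arms carry at most two vertices together.

As $h\le\frac16$, we have $b\ge\frac12$, and (6) fails. This proves part 2.

For part 3, contract $\sigma$. Consider the arm from $F_0=(0,1)$ through $\sigma=(1,0)$ to a general fibre $w_\infty=(3,-1)$. Here $s\ge U(1-b-h)=U/3$, so $d(w_\infty)\le1$. By Lemma 4.1 this arm has at most one vertex.

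**Type D.** Now $\varepsilon=\alpha(G)\ge1+\frac2m-2\beta-h=1+b-2\beta$.

If $\varepsilon>1$, then $N=1$. Indeed, by (D), two vertices would force $\beta=0$, and $H$ would have multiplicity $1/m\ge h$ at the point of tangency. Then $H$ could not also meet $F_0$ in a general point. This proves part 1. From now on assume $U\ge1$.

*Part 2.* Here $\varepsilon>1-b\ge\frac13+h$. By (4), all vertices have $A\le2$. By Lemma 4.2 there are no side vertices, where we use $\sigma$ as the second axis at the image of $F_0$. The $C$-arm and the $E$-arm each cost at most $hU/2<(3-U)/6$.

By (2), the candidates $2E=(2,1)$ and $E+G=(1,\frac32)$ cost too much. So the $E$-arm is empty.

Two vertices on the $C$-arm, counting $G$, would have $y=2$ and $y=1$. This forces $U\ge2$ and $m=3$. The second vertex then has $x\ge2$ and costs at least $(3-U)/6$, which is impossible.

The remaining candidates are the collinear points $G+F_0$, $2F_0$ and $F_0+\sigma$. If two were vertices, convexity would give $1-b=\alpha(\sigma)\ge\frac12\ge\alpha(F_0)\ge1-\theta$. This contradicts $\theta<b$. So $N\le2$.

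*Part 3.* Contract $E,F_0,\sigma$ to get $Z=\mathbb P(1,2,5)$. Here $G^2=\frac1{10}$, $\tau=\frac13+\varepsilon$ and $h\le\tau/5$. The $C$-arm, the $E$-arm and the $\sigma$-arm have widths $3,2,5$; the last ends at a general fibre. Their costs satisfy
$$\kappa_C+\kappa_E+\kappa_\sigma\le(U+3)/30, \tag{7}$$
strictly if $G$ is a vertex.

*Step 1: $U\le6$.* Otherwise $\tau<\frac12$. Any other fibre, with coefficient $\beta'$, has $2\beta'+5h\le\tau$. By (V1) that fibre is its own only vertex, so $\beta'=0$.

Consider a vertex centred at a point of $G$ of width $r=1,2,3,5$. Since $\mu<\frac1{20}$, (1) gives $x\le1,2,3,6$ respectively, while $y\ge1,\frac12,1,\frac35$. So no vertex is bad. Lemma 4.3 gives $\tau\le3\varepsilon$, a contradiction.

*Step 2: the two short arms.* Now $h<\min(\varepsilon,\frac13)$, so there are no side vertices, by (4) and Lemma 4.2. The total cost is at most $\frac3{10}$.

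By Lemma 4.1 and (2), the $C$-arm has at most one vertex. Such a vertex has $x\le2$ and satisfies
$$\kappa_C\ge\frac{3y-(3-x)U}{3x}>0. \tag{8}$$
Vertices on the $E$-arm have $y\ge x/2$, so (2) forces $x=1$. Hence there is at most one. It has $2y$ odd, and $\kappa_E\ge(2y-U)/2>0$.

*Step 3: the $\sigma$-arm has at most two vertices.* In lattice coordinates $(x,z)$ take $G=(0,1)$, $F_0=(1,0)$, $\sigma=(2,-1)$ and $w_\infty=(5,-3)$. Put $z'=z+3$ and $V=U+3\in[4,9]$. In the coordinates $(x,z')$ the polygon runs from $(0,V)$ to $(5,0)$. Its initial slope is $-s$, where $s=V/5-\kappa_\sigma\ge V/6$. So vertices satisfy
$$V(5-x)/5<z'\le V-sx\le V(6-x)/6. \tag{9}$$
Their height $x+2z'-6$ is positive, which forces $x\le5$.

Along the polygon, $d=V-z'-sx$ increases by at most $V/6\le\frac32$. Consider chords joining successive lattice corners. A non-vertical chord following a chord of horizontal width $l$ increases $d$ by more than $1/l$. A vertical chord increases it by at least $1$.

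Suppose there were three vertices. These estimates exclude every triple of $x$-coordinates except $(1,4,5)$, and that triple requires $V>8$. Then $s>\frac43$, so the three values of $z'$ are at least $8,3,1$. Hence $V\ge8+s>9$, a contradiction.

*Step 4.* Suppose $N\ge4$. Then the $\sigma$-arm is occupied, and so are at least two of $G$, the $C$-arm and the $E$-arm.

If $G$ is a vertex, then $U$ is an integer and the $E$-arm is empty. Then (7) and (8) force $U=5$.

If $G$ is not a vertex, both short arms are occupied. The bound on $\kappa_E$ gives $2<U<3$ or $\frac92\le U<5$. In the first range, (9) has no integer solution with $1\le x\le5$.

So $\frac92\le U\le5$ in all cases, and (8) gives $\kappa_C\ge\frac16$. For $x=1,\dots,5$, (9) gives $z'\ge7,5,4,2,1$ respectively. Hence
$$\kappa_\sigma\ge\frac{z'-8(5-x)/5}{x}\ge\frac1{10}.$$
Thus $\kappa_C+\kappa_\sigma\ge\frac4{15}\ge(U+3)/30$. This contradicts (7), because either $G$ is a vertex or $\kappa_E>0$. ∎

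## 6. Genus one

**Proposition 6.1.** *Let $g=1$. If $m\ge6$, or if $m\ge3$ and $(S,\Delta)$ is K-semistable, then $\rho\le9$.*

Here $C\equiv-K_X$ and $D\equiv C/m$ on $X$. If $X=\mathbb P^2$, then $\rho=1$ by (V1). So we may take $W=\mathbb F_e$, necessarily with $e\le2$.

Let $\varepsilon_0$ be the minimum of $\alpha$ over the curves of $X$ other than $C$. A divisor with $A=1$ that is not on $X$ is centred on $C$. The boundary has normal crossings there, so such a divisor has $\alpha>\varepsilon_0$.

In a fibre of type A, glue the two arms into a half-plane, with $F_0=(0,1)$ and the two branches of $C$ at $(\pm1,0)$. The function $f(s)=\alpha(s,1)$ is convex, with slopes increasing from $-1/m$ to $1/m$. The components of the fibre of $X$ are consecutive lattice points of height $1$, and any of them can serve as $F_0$.

**Lemma 6.2.** *We have $\alpha\ge\min(\varepsilon_0,\frac13)A$, with strict inequality if $\varepsilon_0>\frac13$.*

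*Proof.* Horizontal curves lie on $X$, and type D follows from (4). In type A, inequality (1) with $\mu\le\frac23$ reduces the claim for attached valuations to the claim for monomial ones. At points of $C$ the boundary on $X$ has normal crossings, so the claim holds there.

It remains to treat a node between components $(0,1)$ and $(1,1)$ of a fibre of $X$. The two models $W$ keeping one or the other component differ by an elementary transformation. Label the components so that $(0,1)$ gives the larger $e\in\{1,2\}$. Then $\sigma$ is attached at some $s\le0$.

Let $b$ be the coefficient of $\sigma$. From $(D-b\sigma)\cdot\sigma\ge1-f(0)$ we get
$$b-\tfrac1m\ge\bigl(\tfrac13-f(0)\bigr)/e.$$
The left side is a lower bound for the slope of $f$ on $s>0$. Hence $f(s)\ge(1-s/e)f(0)+s/(3e)$ for $0<s<1$. ∎

### 6.1 The case $\varepsilon_0>1/3$

All vertices have $A\le2$. For each fibre, let $\iota$ be $m$ times the part of $D\cdot C$ supported on that fibre of $W$. We have $mD\cdot C=8$, and $H$ meets $C$ in general points. So $\sum_{N\ge2}\iota<8$. By (3), it suffices to prove $N-1\le\iota$.

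A vertex with $A\le2$ attached to a curve $\Gamma'$ is the blow-up of a point at which the horizontal part of $D$ has multiplicity $\alpha(\Gamma')>\frac13$. Hence a fibre has at most one such vertex. If it exists, then $\Gamma'$ has height $1$ and $\alpha(\Gamma')\le\frac23$.

**Type A.** The asymptotes of $f$ are $\pm s/m+1-(D\cdot C)_{p_\pm}$, where $p_\pm$ are the points of $C\cap F_0$. Therefore
$$\iota\ge s_2-s_1+m\bigl(2-f(s_1)-f(s_2)\bigr)\quad\text{for all }s_1,s_2.$$
There are at most two monomial vertices of each height $1$ and $2$, so $N\le5$. The inequality gives:

- $\iota\ge1$ if there are two monomial vertices of height $1$;
- $\iota\ge2$ if there is a side vertex;
- $\iota\ge3$ if there is a monomial vertex of height $2$.

This settles $N\le4$. If $N=5$, then $f$ takes the value $\frac12$ twice between the two monomial vertices of height $1$. Since $|f'|\le\frac13$, the integer distance between those vertices exceeds $3$. So $\iota\ge4$.

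**Type D.** If $\varepsilon=\alpha(G)>1$, then $N\le2$ by (D), and $N=2$ implies $\iota\ge1$ by (V1).

Let $\varepsilon\le1$. The asymptote on the $C$-arm gives $\iota\ge s+2+m(1-\alpha(s,1))$ for all $s\ge0$. So $\iota\ge2$, and $\iota>3$ if this arm has a vertex with $y=2$. The arm, including $G$, has at most one vertex for each of $y=1,2$. It therefore suffices to show that the two $A_1$-points carry at most two vertices in total.

At the image of $E$, the candidates are $G+E$, $2E$, and one blow-up of a point of $E$. If the second axis is chosen through that point, they are collinear. So at most two occur. The same holds at the image of $F_0$.

If two occur at one $A_1$-point, convexity gives $\varepsilon\ge\frac12$. Then (1) shows that any occupied $A_1$-point has $\mu\ge\frac14$. The sum of the two values of $\mu$ is at most $\frac13$, so the other point is empty. Hence $\rho\le9$.

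### 6.2 The case $\varepsilon_0\le1/3$

Choose $G\subset X$ with $\varepsilon:=\alpha(G)=\varepsilon_0$. Then $\alpha\ge\varepsilon A$. The coefficient of $G$ is at least $\frac23$, so $G$ is vertical for every ruling. If it lies in a fibre of type D, then by (4) we may take it to be the curve called $G$ in §4.3.

**Three models.** We can arrange one of the following.

- **(a)** $X$ maps to $Z=\mathbb P^2$, and $G$ is a line.
- **(b)** $W=\mathbb F_2$, $G$ is a fibre of type A, and $X$ has no other singular fibre. Contracting $\sigma$ gives $Z=\mathbb P(1,1,2)$.
- **(c)** $W=\mathbb F_2$, $G$ lies in a fibre of type D, and $X$ has no other singular fibre. Contracting $E,F_0,\sigma$ gives $Z=\mathbb P(1,2,3)$.

Indeed, in type A take $F_0=G$. Then $W\ne\mathbb P^1\times\mathbb P^1$, since $G$ is vertical for every ruling. If $W=\mathbb F_2$ and another fibre is singular, an elementary transformation in that fibre gives $\mathbb F_1$. The case $W=\mathbb F_1$ gives (a).

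In type D, unless (c) can be arranged, elementary transformations give $W=\mathbb P^1\times\mathbb P^1$. For the other ruling, $G$ lies in a fibre of type A.

Write the boundary on $Z$ as $aC+(1-\varepsilon)G+R$. In the three models, respectively,
$$-K_Z\equiv tG,\quad t=3,4,6;\qquad G^2=1,\tfrac12,\tfrac16;\qquad R\equiv\tau G,\quad \tau=\tfrac tm-1+\varepsilon>0 .$$
Put $\nu=1,1,2$ respectively. In (b) and (c), a fibre has class $\nu G$. In all cases $\nu\tau G^2\le\frac49$.

In (a), $G$ is transversal to $C$. Otherwise the second blow-up $v$ along $C$ at the point of tangency has
$$\alpha(v)=\tfrac2m-1+2\varepsilon-v(R)\le\varepsilon.$$
So $v$ lies on $X$. Some $(-1)$-curve of $Y$ then lies over the point, so $H$ passes through the point. This gives $\alpha(v)<\varepsilon$, a contradiction.

**Counting.** The three arms have widths $(m,m,m)$, $(m,m,2)$ or $(m,2,3)$. The $\sigma$-arm ends at a general fibre, with one exception.

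In (b) and (c), another fibre $F'$ with positive coefficient must be a branch curve, by (V2). The value of $\tau$ allows this only if $m=3$, and then $F'$ is unique and has multiplicity $2$. If $F'$ exists, we let the $\sigma$-arm end at $2F'$ and remove $\frac12F'$ from $R$.

By (V1), every vertex exceptional over $Z$ is centred on $G$, and no side vertex is attached to $\sigma$.

Let $\kappa=U\,(R\cdot G)$ be the total available cost. By Lemma 4.2 there are at most $\lfloor\nu\kappa\rfloor$ side vertices. Lemma 4.1 applies to each arm with $z=A$, because $\alpha\ge\varepsilon A$. Since $\rho$ is at most $1$ plus the number of vertices exceptional over $Z$, we obtain
$$\rho<1+\sum_{i=1}^3\max(1,r_i-2)+\kappa\max_i r_i+\lfloor\nu\kappa\rfloor. \tag{10}$$

Using only $\tau>0$ and $\varepsilon\le\frac13$, we get the following bounds.

| model | $m$ | widths | $\kappa\le$ | bound in (10) |
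|---|---|---|---|---|
| (a) | 3 | 3, 3, 3 | 1 | 8 |
| (a) | 4 | 4, 4, 4 | 1/4 | 8 |
| (b) with $F'$ | 3 | 3, 3, 4 | 1/4 | 6 |
| (b) | 4 | 4, 4, 2 | 1/2 | 8 |
| (b) | 5 | 5, 5, 2 | 1/5 | 9 |
| (c) with $F'$ | 3 | 3, 2, 6 | 1/6 | 8 |
| (c) | 6 | 6, 2, 3 | 1/6 | 8 |
| (c) | 7 | 7, 2, 3 | 2/21 | 26/3 |
| (c) | 8 | 8, 2, 3 | 1/24 | 28/3 |

This proves the proposition for $m\ge6$. The remaining cases are (b) with $m=3$ and (c) with $m\le5$, both without $F'$. Assume now that $(S,\Delta)$ is K-semistable.

If $\tau\le3\varepsilon$, then $\kappa\le3G^2$, and (10) gives $\rho<19/2$. So assume $\tau>3\varepsilon$. By Lemma 4.3 there is a bad vertex.

**Locating a bad vertex.** The divisor $R$ contains no branch curve, since its horizontal degree is less than $\frac12$. So a bad vertex is centred at a point of $G$, and it has $xG^2>y$. We exclude the following locations.

- At a point of width $1$, (1) gives $x=1\le y$.
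- At the image of $E$ in (c), (1) gives $x\le3\le6y$.
- At $C\cap G$ in (c), (1) gives $(1-\varepsilon)x/6+\varepsilon y\le1$. Since $y\ge1$, we get $x\le6\le 6y$.
- At the image of $\sigma$, monomial vertices lie between $G$ and $\sigma$. In that range $y/G^2-x$ is $r$ times the height, so it is nonnegative. A side vertex attached to $\Gamma'$ has $x=r+jx(\Gamma')$ and $y=jy(\Gamma')$, where $\Gamma'$ has height at least $1$. Again $xG^2\le y$.

So we are in (b), with $m=3$, $\tau=\frac13+\varepsilon$ and $\varepsilon<\frac16$. The bad vertex is centred at some $q\in C\cap G$. By (1), badness means $x\ge y+4$.

A monomial divisor $\Gamma'$ over $q$ has $\alpha(\Gamma')\ge\frac13-\frac\tau2+\varepsilon=\frac\tau2=R\cdot G$. Equality is possible only for $\Gamma'=(1,1)$. By Lemma 4.2, a side vertex over $q$ therefore requires all of $R$ to pass through one attaching point on $(1,1)$. It has $(x,y)=(4,1)$ and is not bad. Thus the bad vertex is monomial.

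**The last configuration.** Put $f(s)=\alpha(s,1)$ on the arm at $q$. We claim that $f(3)<\frac23$.

Suppose instead that $f(3)\ge\frac23$. Then $w(R)\le\tau y$ whenever $x\le3y$. A vertex with $x>3y$ has $y=1$, because $f(x/y)=1/y$. It also has $x\le4$, because convexity gives $f(5)>1$. So no vertex on this arm is bad, which proves the claim.

Let $\Sigma\in|\sigma+2F|$ be the section having contact of order at least $3$ with $C$ at $q$. Let $b'$ be its coefficient in $R$, so $b'\le\tau/2<\frac14$. If $b'=0$, the valuation $(3,1)$ has order at most $R\cdot\Sigma=\tau$ on $R$, which gives $f(3)\ge\frac23$. Hence $b'>0$.

By (V2), $\Sigma$ is a contracted $(-2)$-curve disjoint from $C$ on $Y$. No point of $C\setminus G$ is blown up, so the contact order is $4$. Thus $\Sigma$ meets the curve $\Gamma_4=(4,1)$ on $Y$. The coefficient $\beta=1-f(4)$ of $\Gamma_4$ satisfies $0<\beta\le2b'<\frac12$, so $\Gamma_4$ is contracted.

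The right slope of $f$ at $4$ is at most $\beta$. If $(5,1)$ lies on $Y$, this follows from $f(5)\le1$. Otherwise $\Gamma_4$ meets $C$, so $\beta\ge\frac13\ge f'$. The curve $\Sigma$ contributes a bend of at least $b'$, so the left slope at $4$ is at most $\beta/2$.

We may therefore replace $f$ on $[4,6]$ by the linear function from $f(4)$ to $1$, and convexity is preserved. Apply Lemma 4.1 with $w_\infty=(6,1)$. If $\kappa_1$ is the cost at $q$, then
$$0\le d:=d(w_\infty)=6\kappa_1-U-1,$$
and fewer than $4+d$ vertices on this arm have $x<4y$. At most one has $x\ge4y$, because $f(4)>\frac12$.

The total available cost is $U/6+\frac12$. So the total cost $\kappa'$ of all other points of $G$ satisfies $d+6\kappa'\le2$. There are no side vertices over those points, since each would cost at least $1$. There are none over $q$, since $\Sigma$ does not pass through an attaching point on $(1,1)$. Applying Lemma 4.1 to the other two arms gives
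$$\rho<1+(4+d)+1+(2+3\kappa')\le10.$$
This proves Proposition 6.1. ∎

## 7. Proof of the Main Theorem

*Necessity.* Kollár's results [Ko1] restrict $T$ to the rows of the table, and exclude $k=0$ when $30\mid m$. If there is torsion, §2 shows that the structure is quasi-regular, with $k=\rho(S)-1$. In the Sasaki–Einstein case the base is K-semistable. Propositions 5.1 and 6.1 give all the upper bounds on $k$.

*Sufficiency.* The torsion-free case is in [Ko2], and the case $k=0$ is in [PW]. The manifolds $M_\infty\#2M_3$, $M_\infty\#3M_3$ and $M_\infty\#2M_4$ are in [BN]. Propositions 3.1–3.3 give the remaining Sasaki–Einstein entries and the final assertion. Proposition 3.4 gives the additional positive Sasakian entries. ∎
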